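\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title[On the Chern conjecture]{\textbf{On the Chern conjecture for embedded hypersurfaces with boundedly many constant mean curvatures}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $k_0$ such that a closed embedded minimal hypersurface $M^n\subset S^{n+1}(1)$ is isoparametric whenever its shape operator $A$ has constant $\tr(A^j)$ for $j=2,\ldots,k_0$. There is no restriction on the dimension or on the scalar curvature. The theorem of Tang and Yan requires $n-1$ constant traces and non-negative scalar curvature, while Chern's conjecture predicts that $k_0=2$.
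\end{abstract}

\section{\textbf{Introduction}}

Let $M^n$ be a closed minimal hypersurface of the unit sphere, with shape operator $A$. Put $f_j=\tr(A^j)$ and $S=f_2$, so that the scalar curvature is $R_M=n(n-1)-S$. The hypersurface is isoparametric when its principal curvatures are constant, that is, when every $f_j$ is constant. The following problem goes back to Chern \cite{Che68}, and was put in this form in \cite{Ver86}.

\vspace{2mm}\noindent
\textbf{Chern's conjecture.} \emph{If $f_2$ is constant, then $M^n$ is isoparametric.}
\vspace{2mm}

Chang \cite{Cha93} proved it for $n=3$, and it is open for every $n\geq4$. One line of work restricts the possible constants $S$. Simons \cite{Sim68} showed that $S=0$ or $S\geq n$, and Peng and Terng \cite{PT83} found a gap above $n$. Li, Xu, Xu and Zhao \cite{LXXZ26} have widened this gap to $(n,8n/5]$. When $f_3$ is also constant, the sharp gap $(n,2n)$ is due to Ge, Tan, Yan and Zhang \cite{GTYZ25} and to Guan \cite{Gua26}.

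A second line keeps the conclusion of the conjecture and prescribes more traces. It began with de Almeida and Brito \cite{dB90} for $n=3$ and was continued by Tang, Wei and Yan \cite{TWY20}. Its main result is the following.

\vspace{2mm}\noindent
\textbf{Theorem (Tang--Yan \cite{TY23}).} \emph{A closed hypersurface $M^n\subset S^{n+1}$, $n>3$, with $R_M\geq0$ and constant $f_1,\ldots,f_{n-1}$ is isoparametric.}
\vspace{2mm}

For minimal hypersurfaces of dimension four, He, Xu and Zhao \cite{HXZ26} removed the sign condition. Ge, Liu, Luo and Yan \cite{GLLY26} showed in that dimension that $f_4$ can take the place of $f_3$; see also \cite{DK26}. All these results leave only one symmetric function of the principal curvatures free, whereas the conjecture leaves $n-2$ of them free. It is asked in \cite{GLLY26} whether the sign condition can be removed in all dimensions, and whether fewer traces suffice.

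For embedded minimal hypersurfaces, we show that the number of traces need not grow with the dimension at all.

\begin{thm}\label{main}
There is an absolute constant $k_0$ with the following property. Let $M^n$ be a closed embedded minimal hypersurface of $S^{n+1}(1)$, of any dimension $n$. If $f_2,\ldots,f_{k_0}$ are constant, then $M^n$ is isoparametric.
\end{thm}

By Newton's identities, the hypothesis says that the first $k_0$ mean curvatures are constant. The known properties of minimal isoparametric hypersurfaces \cite{PT83,TY13} give at once:

\begin{cor}
Under the same hypotheses, $S\in\{0,n,2n,3n,5n\}$ and $R_M\geq0$. Moreover the first eigenvalue of the Laplacian of $M^n$ is $n$, as Yau's conjecture predicts.
\end{cor}

\begin{rem}
Theorem \ref{main} does not settle Chern's conjecture. For embedded hypersurfaces it reduces the conjecture, in all dimensions at once, to the constancy of the fixed finite list $f_3,\ldots,f_{k_0}$. The proof is by contradiction and gives no value for $k_0$. It uses both minimality and embeddedness.
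\end{rem}

The proof does not use the differential forms of \cite{dB90,TY23}. The hypothesis makes the parallel hypersurfaces very close to $M$ have almost constant mean curvature. Using the heat flow of the sphere, we carry this property all the way to the first focal points. Each side of $M$ is then a disc bundle, and M\"unzner's topological theorem confines the principal curvatures to at most eight narrow clusters. Finally, Simons' identity for parallel hypersurfaces shows that each cluster is a single point. Every estimate is independent of the dimension. The positivity of iterated gradients along the heat flow, which we use for the first step, is classical; see \cite{Led95}.

Section 2 collects facts on parallel hypersurfaces. Section 3 contains two lemmas on clusters of principal curvatures. Section 4 proves Theorem \ref{main}, with the heat flow argument placed at the end.

\section{\textbf{Parallel hypersurfaces of minimal hypersurfaces in spheres}}

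Let $M^n$ be closed, embedded and minimal, with constant $S>0$. It is connected and divides the sphere into two domains $\Omega_\pm$. Let $x$ be the position vector and $\nu$ the unit normal pointing into $\Omega_+$, with $d\nu=-A\,dx$. Write the principal curvatures as $\lambda_1\geq\cdots\geq\lambda_n$, with $\lambda_i=\cot\theta_i$ and $0<\theta_i<\pi$. Put
$$\sigma=S+n=\sum_i(1+\lambda_i^2),$$
$$\Lambda_+=\max_M\lambda_1=\cot r_+,\qquad \Lambda_-=\max_M(-\lambda_n)=\cot r_-,$$
where $0<r_\pm<\pi/2$. Statements about $\Omega_+$ apply to $\Omega_-$ after reversing $\nu$. Simons' identities read $\Delta A=(n-S)A$ and $|\nabla A|^2=S(S-n)$. In particular $S\geq n$.

Let $\gamma_p(t)=\cos t\,x+\sin t\,\nu$, and let $\rho$ be the distance to $M$ in $\Omega_+$. By Howard's rolling theorem \cite[Theorem 3]{How99}, the map $(p,t)\mapsto\gamma_p(t)$ is a diffeomorphism from $M\times[0,r_+)$ onto $\{\rho<r_+\}$, and $\rho(\gamma_p(t))=t$ there. Off the cut locus, $\Delta\rho=-y$, where
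\begin{equation}\label{y}
y(t,p)=\sum_i\cot(\theta_i-t)=z\sum_i\frac{1+\lambda_i^2}{1-\lambda_iz},\qquad z=\tan t.
\end{equation}
The second equality uses $\tr A=0$. The function $y$ increases with $t$, and
\begin{equation}\label{ybound}
y\leq\frac{\sigma\sin t\sin r_+}{\sin(r_+-t)}\quad(t<r_+),\qquad
|\partial_t^jy|\leq C_j\sigma t^{1-j}\quad(t\leq r_+/2).
\end{equation}
The last bound is Cauchy's estimate on the disc of radius $t/10$ about $t$. Here and below, the constants $c,C,C_j$ are independent of $n$ and $M$.

\begin{lem}\label{der}
The Hilbert--Schmidt norms satisfy $|\nabla^jA|\leq C_j\sigma^{(j+1)/2}$.
\end{lem}

\begin{proof}
Dilate so that $\sigma=1$. The curvature $\kappa$ of the sphere then satisfies $n\kappa\leq1$. Commute $\Delta$ with $\nabla^j$ in $\Delta A=(n\kappa-S)A$, using the Gauss equation. The constant part of the curvature tensor contributes at most $C_jn\kappa|\nabla^jA|$. The other commutator terms are contractions of $\nabla^aA\otimes\nabla^bA\otimes\nabla^cA$ with $a+b+c=j$. No factor is contracted with itself, since $\tr A=0$ and $\operatorname{div}A=0$. So each term is bounded by the product of the three norms.

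If the lemma holds below order $j$, we obtain $|\Delta\nabla^jA|\leq C_j(1+|\nabla^jA|)$. For a large constant $K=K(j)$, it follows that
$$\Delta\big(|\nabla^jA|^2+K|\nabla^{j-1}A|^2\big)\geq|\nabla^jA|^2-C_j'.$$
Evaluating at a maximum point completes the induction.
\end{proof}

We also need the following purely topological result; see \cite{Mun81} or \cite[Chapter 3]{CR15}.

\vspace{2mm}\noindent
\textbf{M\"unzner's theorem.} \emph{Suppose that a closed connected hypersurface divides $S^{n+1}$ into two smooth disc bundles over closed manifolds, with fibres of dimensions $m_++1\geq2$ and $m_-+1\geq2$. Then $2n=g(m_++m_-)$ with $g\in\{1,2,3,4,6\}$.}

\section{\textbf{Preliminaries for the proof of Theorem \ref{main}}}

\subsection{Notations.}
Suppose that Theorem \ref{main} is false. For each $k$ there is then a non-isoparametric $M=M_k$ as in Section 2 with $f_2,\ldots,f_k$ constant. Newton's identities force $n>k$, so $\sigma\to\infty$. We omit the index $k$ and pass to subsequences freely. All statements are for large $k$ and are uniform on $M$.

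We measure lengths in the unit $\sigma^{-1/2}$. Thus a distance $t$ has size $\sqrt\sigma\,t$, and a curvature $\lambda$ has size $|\lambda|/\sqrt\sigma$. In this unit the sphere has curvature $\kappa=1/\sigma$, and $\sum(\kappa+\lambda_i^2)=1$. Each $\nabla^jA$ is bounded, and $r_\pm$ are bounded below. Formulas with trigonometric functions will still be written for the unit sphere.

Given a parameter $\mu=\mu_k\to\infty$, we call a quantity
\begin{itemize}
\item \emph{tame} if its size is $O(\mu^C)$ for some $C$;
\item \emph{sizable} if it is positive and its reciprocal is tame;
\item \emph{negligible} if its size is $O(\mu^{-L})$ for every $L$.
\end{itemize}
We write $a\approx b$ if $a-b$ is negligible. Multilinear maps are measured in operator norm unless we say otherwise. Taylor's formula along geodesics gives the following principle, with no dependence on the dimension.

\vspace{1mm}\noindent
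\textbf{(I)} \emph{If a map is negligible on a ball of sizable radius and has tame derivatives of each order there, then its derivatives at the centre are negligible.}
\vspace{1mm}

We call $\Omega_+$ \emph{$\mu$-regular} if $r_+$ is tame and there is an integer $m=m_+\geq1$ such that, at every point,
$$\lambda_1\approx\cdots\approx\lambda_m\approx\Lambda_+,\qquad \Lambda_+-\lambda_{m+1}\ \text{is sizable}.$$
In that case $m\leq2\sigma\sin^2r_+$ is tame. We shall also meet an approximate form of Cartan's formula:
\begin{equation}\label{cartan}
\sum_{i>m}\frac{1+\Lambda_+\lambda_i}{\Lambda_+-\lambda_i}=\sum_{i>m}\cot(\theta_i-r_+)\approx0.
\end{equation}

\subsection{Discussion on narrow clusters.}
In this subsection all formulas are written in the unit $\sigma^{-1/2}$.

\begin{lem}\label{collapse}
Let $\delta>0$ be negligible. Suppose that at some point each principal curvature lies within $\delta$ of one of the bounded numbers $\xi_1,\ldots,\xi_s$, where $s\leq8$ and their mutual distances are sizable. Assume that either

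\textup{(a)} $\sigma$ is tame, or \quad \textup{(b)} $s=2$ and $\xi_2=0$.

\noindent Let $\mathcal C\neq\varnothing$ be the cluster of principal curvatures near $\xi_1$. Then $\operatorname{diam}\mathcal C\leq\delta^L$ for each fixed $L$, and
$$\sum_{\lambda_j\notin\mathcal C}\frac{\kappa+\xi_1\lambda_j}{\xi_1-\lambda_j}\approx0.$$
\end{lem}

\begin{proof}
In both cases $\kappa+\xi_1^2$ is sizable, so the cardinality $m$ of $\mathcal C$ is tame. Let $h_{ijl}$ and $h_{ijlr}$ be the components of $\nabla A$ and $\nabla^2A$ in a principal frame. For functions $p,q$, with divided differences denoted by brackets, put
\begin{align*}
Z(p,q)&=\sum_{i,j}p(\lambda_i)q(\lambda_j)(\lambda_i-\lambda_j)(\kappa+\lambda_i\lambda_j),\\
I(p,q)&=Z(p,q)+\sum_{i,j,l}h_{ijl}^2\big(p[\lambda_i,\lambda_j]q(\lambda_l)-q[\lambda_i,\lambda_j]p(\lambda_l)\big).
\end{align*}
If $p=\varphi'$, then
$$\nabla^2_{ll}\tr\varphi(A)=\sum_ip(\lambda_i)h_{iill}+\sum_{i,j}p[\lambda_i,\lambda_j]h_{ijl}^2.$$
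This vanishes when $p$ is a polynomial of degree less than $k$. Multiply by $q(\lambda_l)$, sum over $l$, and antisymmetrize in $p,q$. The Ricci identity $h_{iill}-h_{llii}=(\lambda_i-\lambda_l)(\kappa+\lambda_i\lambda_l)$ gives $I(p,q)=0$ for polynomials of degree less than $k$.

Let $\|p\|$ be the $C^1$ norm on the union of the convex hull of $\mathcal C$ and the intervals $[\xi_a-\delta,\xi_a+\delta]$, $a\geq2$. The sum $\sum\lambda_ip(\lambda_i)$ is at most a tame multiple of $\|p\|$. In case (a) this is clear. In case (b), replace $p$ by $p-p(0)$, using $\tr A=0$. Since
$$(\lambda_i-\lambda_j)(\kappa+\lambda_i\lambda_j)=\lambda_i(\kappa-\lambda_j^2)-\lambda_j(\kappa-\lambda_i^2),$$
both $Z(p,q)$ and $I(p,q)$ are at most a tame multiple of $\|p\|\|q\|$.

Fix $\xi\in\mathcal C$ and put $\delta_1=\operatorname{diam}\mathcal C$. Let $d$ be negligible, with $d\geq\delta_1^{9/10}$ and $d\geq\delta^L$. Set $w(\lambda)=(\xi\pm d-\lambda)^{-1}$. Interpolate $w^2$ and $w^3$ by polynomials, to order $100$ at $\xi$ and to order $109L+1$ at the other centres. The coefficients are at most a tame multiple of $d^{-102}$. By Taylor's formula, the errors in $\|\cdot\|$ are at most a tame multiple of $d^7$. As $\|w^2\|,\|w^3\|\leq Cd^{-4}$, we get $|I(w^2,w^3)|\leq1$.

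Put $w_i=w(\lambda_i)$. Using $w[\lambda_i,\lambda_j]=w_iw_j$ and the symmetry of $h_{ijl}$, we compute
$$-I(w^2,w^3)=\sum_{i<j}w_i^3w_j^3(\lambda_i-\lambda_j)^2(\kappa+\lambda_i\lambda_j)+\sum_{i,j,l}h_{ijl}^2w_i^2w_j^2w_l^2.$$
This is Simons' identity for a parallel hypersurface. Hence the first sum is at most $1$. We split it into three parts.
\begin{itemize}
\item The pairs inside $\mathcal C$ contribute at least a sizable multiple of $\delta_1^2d^{-6}$.
\item The pairs outside $\mathcal C$ contribute a tame amount, by the bound on $Z$.
\item The mixed pairs contribute $\pm m\Gamma d^{-3}$, where $\Gamma=\sum_{\lambda_j\notin\mathcal C}\frac{\kappa+\xi\lambda_j}{\xi-\lambda_j}$. The error is at most a tame multiple of $d^{-2}+\delta_1d^{-4}\leq2d^{-26/9}$.
\end{itemize}
Thus, for both signs,
$$\mu^{-C}\delta_1^2d^{-6}\pm m\Gamma d^{-3}\leq\mu^Cd^{-26/9}.$$
If $\delta_1>\delta^L$, take $d=\delta_1^{9/10}$ and add the two inequalities. This gives $\delta_1^2\leq\mu^{2C}\delta_1^{14/5}$, which is impossible for negligible $\delta_1>0$. Taking instead $d=\delta^{1/2}$ gives $\Gamma\approx0$.
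\end{proof}

\subsection{Discussion on a regular side.}

\begin{lem}\label{geom}
Suppose that $\Omega_+$ is $\mu$-regular, and write $r=r_+$, $m=m_+$.
\begin{enumerate}
\item For each $p\in M$ there is $p'\in M$ whose principal curvatures, counted with multiplicity, are $\cot(2r-\theta_i(p))$ up to negligible errors.
\item $\overline{\Omega}_+$ is diffeomorphic to a disc bundle over a closed manifold, with fibres of dimension $m+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E_p$ be the sum of the eigenspaces of $\lambda_1,\ldots,\lambda_m$, and let $H_p$ be its orthogonal complement in $T_pM$. The projection $\pi$ onto $E$ has tame derivatives, by Lemma \ref{der} and the spectral gap. Put
$$\zeta=\cos r\,x+\sin r\,\nu,\qquad\eta=\sin r\,x-\cos r\,\nu,\qquad\mathcal N_p=E_p\oplus\mathbb R\eta(p).$$
Then $T_{\zeta(p)}S^{n+1}=H_p\oplus\mathcal N_p$. The differential $d\zeta=\cos r-A\sin r$ is negligible on $E$, and it maps $H$ onto $H$ with tame inverse. Consider the round $m$-sphere through $p$,
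$$\Sigma_p=\{\cos r\,\zeta(p)+\sin r\,\xi:\ \xi\in\mathcal N_p,\ |\xi|=1\}.$$

\emph{Step 1: every point of $\Sigma_p$ is negligibly close to a point $q\in M$ with $\zeta(q)\approx\zeta(p)$.}
Since $(A-\Lambda_+)\pi\approx0$, principle (I) gives
$$(\nabla A)\pi+(A-\Lambda_+)\nabla\pi\approx0,$$
and so $\pi(\nabla A)\pi\approx0$. Let $X,Y\in E$ be unit vectors. The Codazzi equation gives $(\nabla_XA)Y\approx0$, and hence $(\nabla_X\pi)Y\approx0$. The second fundamental form of $M$ in $\mathbb R^{n+2}$ on $X,Y$ is $\approx-\langle X,Y\rangle\eta/\sin r$, and $d\eta(X)\approx X/\sin r$. Therefore both $\zeta$ and the projection onto $\mathcal N$ have negligible derivatives along $E$.

Let $\beta$ be a unit speed geodesic of $\Sigma_p$ starting at $p$, of length at most $\pi\sin r$. Solve $q'=\pi_q\beta'$ on $M$ with $q(0)=p$. Along this curve, $\zeta(q)\approx\zeta(p)$ and $\mathcal N_q\approx\mathcal N_p$. Write $\beta=\cos r\,\zeta(p)+\sin r\,\xi$ and $e=x(q)-\beta$. Then
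$$e\approx\sin r\,(\eta(q)-\xi),\qquad e'\approx-\langle\eta(q)-\xi,\beta'\rangle\eta(q).$$
So $|e'|\leq|e|/\sin r$ up to a negligible error, and Gronwall's inequality gives $e\approx0$.

\emph{Step 2: proof of (1).}
By the rolling theorem and Lemma \ref{der}, the nearest point projection onto $M$ has tame derivatives on a neighbourhood of sizable width. Let $p'=\iota(p)$ be the projection of the antipode $\gamma_p(2r)$ of $p$ in $\Sigma_p$. Step 1 gives $\zeta\circ\iota\approx\zeta$ and
$$x\circ\iota\approx\cos2r\,x+\sin2r\,\nu,\qquad\nu\circ\iota\approx\sin2r\,x-\cos2r\,\nu.$$
By (I), $d\iota\approx B$ and $A(p')\,d\iota\approx-B'$, where
$$B=\cos2r-A\sin2r,\qquad B'=\sin2r+A\cos2r.$$
Since $B\cos2r+B'\sin2r$ is the identity, $B$ has a tame inverse. Thus $A(p')\approx-B'B^{-1}$, whose eigenvalues are $\cot(2r-\theta_i(p))$.

\emph{Step 3: $\zeta(M)$ is locally close to a single sheet.}
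Let $N_p$ be the image under $\zeta\circ\exp_p$ of a ball in $H_p$ of small sizable radius. It is an embedded $(n-m)$-disc with tame derivatives. Its normal space at each of its points $\zeta(p_1)$ is $\approx\mathcal N_{p_1}$. Choose a sizable $\varepsilon$, smaller than these radii and the reciprocals of the tame bounds in use by a large power of $\mu$.

Suppose $\dist(\zeta(q),\zeta(p))<10\varepsilon$. Let $\zeta(p_1)$ be the point of $N_p$ nearest to $\zeta(q)$, at distance $d$. Extend the geodesic from $\zeta(p_1)$ through $\zeta(q)$ to length $r$. It ends negligibly close to $\Sigma_{p_1}$, hence to $M$. So $\rho(\zeta(q))\leq r-d$ up to a negligible error. But $\rho(\zeta(q))=r$ by the rolling theorem. Hence $d\approx0$.

Thus $\zeta(M)$ is negligibly close to $N_p$ near $\zeta(p)$. This applies to the points of $N_q$, which has the same dimension as $N_p$ and tame curvature. Therefore $H_q\approx T_{\zeta(p_1)}N_p$ as well.

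\emph{Step 4: smoothing.}
We average, in the spirit of \cite{Wei00}. For $v\in S^{n+1}$ with $\dist(v,\zeta(M))<\varepsilon$, put
$$\mathcal D_v=\{q\in M:\ \dist(v,\zeta(q))<2\varepsilon,\ v-\zeta(q)\perp H_q\}.$$
This set contains the minimum points of $\dist(v,\zeta(\cdot))$. By Step 3, for $q\in\mathcal D_v$ the point $\zeta(q)$ is negligibly close to the foot of $v$ on the local sheet $N_p$. In particular $\mathcal D_v$ is compact. Along $H$, the derivative of the defining equation is $-d\zeta$ plus a tame multiple of $\varepsilon$, so it has a tame inverse. Hence the $\mathcal D_v$ form a smooth family of closed $m$-manifolds.

Let $e(v)$ be the mean of $\frac12\dist(v,\zeta(q))^2$ over $\mathcal D_v$. Its derivatives are tame. Indeed, the implicit function theorem lifts variations of $v$ tamely, and differentiating the volume element of $\mathcal D_v$ involves traces over only $m$ directions. Locally $e\approx\frac12\dist(\cdot,N_p)^2$, and by (I) the same holds for the derivatives.

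So $\nabla^2e$ has $m+1$ eigenvalues near $1$, and the others are near $0$. Let $Q$ be the spectral projection for the former, and put $N=\{Q\nabla e=0\}$. For $\frac12\dist(\cdot,N_p)^2$, the corresponding section vanishes exactly on $N_p$, and transversally. By the implicit function theorem, $N$ is a closed submanifold which is locally a single graph over $N_p$, negligible in $C^2$. Its tube $\mathcal T$ of radius $\varepsilon/2$ is therefore an embedded disc bundle.

A point with $\rho>r-\varepsilon/4$ lies within $\varepsilon/3$ of $\zeta(M)$, because every normal geodesic has a focal point at time $\approx r$. Such a point lies in the interior of $\mathcal T$. So $\rho$ is smooth and has no critical point on $\overline\Omega_+\setminus\operatorname{int}\mathcal T$. On $\partial\mathcal T$ we have $\rho\geq r-\varepsilon$. There $\nabla\rho$ points towards some $\zeta(q)$ along $\mathcal N_q$, so it is transverse to $\partial\mathcal T$ and points inward. Hence $\overline\Omega_+\setminus\operatorname{int}\mathcal T$ is a collar, which proves (2).
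\end{proof}

\section{\textbf{Proof of Theorem \ref{main}}}

\subsection{Two criteria for regularity.}
Both criteria apply to either side of $M$.

\begin{lem}\label{bounded}
If $\sigma r_+^2$ is bounded, then $\Omega_+$ is $\mu$-regular for every $\mu$ tending to infinity slowly enough.
\end{lem}

\begin{proof}
We may assume that $\Lambda_+/\sqrt\sigma$ has a positive limit. The measures $\sigma^{-1}\sum\lambda_i^2\delta_{\lambda_i/\sqrt\sigma}$ on $[-1,1]$ have mass at most $1$. Their moments up to order $k-2$ do not depend on the point. Along a subsequence they therefore have one weak limit, the same for every choice of points. Away from $0$, the numbers $\lambda_i/\sqrt\sigma$ then converge uniformly, with multiplicities, to a discrete set. Its largest element is $\lim\Lambda_+/\sqrt\sigma$. This gives a cluster of width $o(1)$, with a gap bounded below.
\end{proof}

The second criterion is proved at the end of the paper.

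\vspace{2mm}\noindent
\textbf{Assertion 4.1.} \emph{Let $\mu=\sigma r_+^2\to\infty$. Suppose that}
\begin{itemize}
\item[(A)] \emph{$y(t,p)\geq c\sigma t$ for $0\leq t\leq r_+/2$;}
\item[(B)] \emph{for each fixed $\alpha>0$, $y(t,p)\approx y(t,q)$ for all $p,q\in M$ and $0\leq t\leq\mu^{-\alpha}r_+$.}
\end{itemize}
\emph{Then $\Omega_+$ is $\mu$-regular and \eqref{cartan} holds.}

\subsection{The first side.}
Choose $\nu$ so that $r_+\leq r_-$. Then $|\lambda_i|\leq\Lambda_+$ everywhere, and $\Lambda_+\geq1$ because $S\geq n$.

Suppose $\sigma r_+^2\to\infty$, and call this parameter $\mu_1$. Formula \eqref{y} gives (A). It also gives (B): the first $k-1$ terms of its power series in $z$ are constant on $M$, and the remainder is at most $2\sigma z(\Lambda_+z)^{k-1}$. If instead $\sigma r_+^2$ is bounded, let $\mu_1\to\infty$ slowly and use Lemma \ref{bounded}. In both cases $\Omega_+$ is $\mu_1$-regular.

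The other side may be much wider than $\Omega_+$, so we need to improve the accuracy. Write $m=m_+$ and put
$$\Lambda'=\max\Big\{1,\ \max_M\max_{i>m}|\lambda_i|\Big\},\qquad\mu'=\sigma/\Lambda'^2\geq\sigma r_+^2.$$

\noindent\textbf{Case 1: $\mu'$ is bounded.} Put $\mu=\mu_1$.

\noindent\textbf{Case 2: $\mu'\to\infty$.} Put $\mu=\mu'$. We claim that $\Omega_+$ is $\mu$-regular, and that \eqref{cartan} holds with respect to $\mu_1$. If $\sigma r_+^2$ is bounded, we choose $\mu_1$ so slowly that $\log\mu_1=o(\log\mu')$. Thus, if $\log\mu'=O(\log\mu_1)$, the claim is already contained in Assertion 4.1.

Otherwise we may assume that $1/\mu'$ is negligible with respect to $\mu_1$. Work with the parameter $\mu_1$ and the unit $\sigma^{-1/2}$, and put
$$\delta=\max\Big\{\mu'^{-1/2},\ \max_M\max_{i\leq m}|\lambda_i-\Lambda_+|\Big\}.$$
Lemma \ref{collapse}(b) gives \eqref{cartan}, and $\lambda_1-\lambda_m\leq\delta^L$ at every point. Take a polynomial $P$ of fixed degree that agrees with $\lambda-\Lambda_+$ to order $L+2$ at $\Lambda_+$ and vanishes to order $L+2$ at $0$. The constant $\tr P(A)$ differs from $\sum_{i\leq m}(\lambda_i-\Lambda_+)$ by at most a tame multiple of $\delta^L$. Compare any point with one where $\lambda_1=\Lambda_+$. We find that $|\lambda_i-\Lambda_+|$ is at most a tame multiple of $\delta^L$ for $i\leq m$. Taking $L=2$ shows that $\delta=\mu'^{-1/2}$, and then taking $L$ arbitrary proves the claim.

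\vspace{1mm}
In both cases, Lemma \ref{geom}(1) applies with the parameter $\mu$. Let $i>m$ and $\lambda_i>0$. If $\theta_i\leq2r_+$, then $\cot(2r_+-\theta_i)$ would exceed $\Lambda_+$ by a sizable amount. So $\theta_i>2r_+$, and
$$\lambda_i\leq\cot(\theta_i-2r_+)\leq\Lambda_-+o(\Lambda').$$
It follows that $\Lambda'\leq2\max\{\Lambda_-,1\}$. Hence $\Lambda'$ is comparable to $1/r_-$, and $\mu'$ is comparable to $\sigma r_-^2$.

\subsection{The second side.}
In Case 1, Lemma \ref{bounded} shows that $\Omega_-$ is $\mu$-regular, if $\mu$ grows slowly enough. In Case 2 we verify (A) and (B) for $\Omega_-$. The relevant function is
$$y_-=z\sum_i\frac{1+\lambda_i^2}{1+\lambda_iz},$$
and all its terms are positive for $t<r_-$.

If $\Lambda_+\leq2\Lambda'$, then (A) is immediate. Otherwise put $\sigma'=\sum_{i>m}(1+\lambda_i^2)$. From \eqref{cartan} and $\tr A=0$,
$$\tfrac12m\Lambda_+\leq\sum_{i>m}\frac{1+\lambda_i^2}{\Lambda_+-\lambda_i}\leq\frac{2\sigma'}{\Lambda_+}.$$
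So $\sigma-\sigma'\leq2m\Lambda_+^2\leq8\sigma'$. The terms with $i>m$ now give (A).

For (B), the terms with $i\leq m$ are constant on $M$ up to negligible errors. Expand the other terms in powers of $z$ to a fixed order $J$. The coefficients are also constant up to negligible errors, since the $f_j$ are constant. The remainder is $O(\sigma z\mu^{-\alpha J})$, and $J$ is arbitrary. So (B) holds, and $\Omega_-$ is $\mu$-regular.

\subsection{Conclusion.}
Lemma \ref{geom}(2) and M\"unzner's theorem give
\begin{equation}\label{count}
n\leq3(m_++m_-).
\end{equation}
Put $\omega=r_++r_-$. Let $\Theta(p)$ be the set of focal times $\theta_i(p)+\pi\mathbb Z$, counted with multiplicity. On a sizable neighbourhood of $[-r_-,r_+]$, it consists of two clusters of negligible width, at $r_+$ and at $-r_-$. By Lemma \ref{geom}(1), the reflection of $\Theta(p)$ about $r_+$ or about $-r_-$ agrees with some $\Theta(p')$ on $[-20\omega,20\omega]$, up to negligible errors.

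We apply the two reflections repeatedly. For every $p$, the set $\Theta(p)$ near $[r_+,r_++8\omega]$ then consists of clusters of negligible width at $r_++j\omega$, $0\leq j\leq8$. Their multiplicities are alternately $m_+$ and $m_-$.

If $8\omega\leq\pi$, the interval $(0,\pi)$ would contain at least $4m_++3m_-$ focal times. It contains exactly $n$, so this contradicts \eqref{count}. Hence $\omega>\pi/8$. As $r_-\geq\omega/2$ and $\sigma r_-^2$ is tame, $\sigma$ is tame. Moreover, the principal curvatures at each point form at most eight clusters of negligible width, at sizable distances from one another.

Choose one principal curvature in each cluster as its centre, and let $\delta$ be the largest diameter of a cluster. If $\delta>0$, Lemma \ref{collapse}(a) gives $\delta\leq\delta^2$, which is impossible. So $M$ has at most eight distinct principal curvatures, and their multiplicities are constant. They are then smooth functions. Differentiating $f_1,\ldots,f_8$ gives a Vandermonde system which forces them to be constant. Thus $M$ is isoparametric, contrary to its choice. This proves Theorem \ref{main}. \qed

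\subsection{Proof of Assertion 4.1.}
Dilate so that $r_+=1$. This changes sizes only by tame factors, and it replaces $\sigma$ by $\mu$. By (A) and \eqref{ybound},
\begin{equation}\label{drift}
\begin{gathered}
y\geq c\mu\min\{t,1\}\ \text{ before the first focal point},\\
y\leq\frac{C\mu}{1-t}\ \ (t<1),\qquad|\partial_t^jy|\leq C_j\mu t^{1-j}\ \ (t\leq\tfrac12).
\end{gathered}
\end{equation}
Choose $\alpha=\alpha_k\to0$ so slowly that $\alpha\log\mu\to\infty$ and (B) holds on $[0,\mu^{-\alpha}]$. Put
$$T=C_0\alpha\log\mu,\qquad T_*=\sqrt\alpha\log\mu,$$
where $C_0$ is a large constant. Note that $T/T_*\to0$.

\vspace{1mm}
\emph{Step 1: the diffusion.}
Let $P_\tau=e^{\tau\Delta/\mu}$ on the sphere, and let $X_\tau$ be the associated diffusion, started at $x$. The cut locus adds a non-positive measure to $\Delta\rho=-y$. So $\rho(X_\tau)$ is the sum of a martingale with quadratic variation $2\tau/\mu$, the integral of $-y/\mu$, and a non-increasing term acting only where $\rho\geq1$; compare \cite{Ken87}.

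Outside an event of negligible probability, the martingale stays below $\mu^{-1/3}$ in absolute value up to time $T_*$. Let $x\in U_0=\{\mu^{-\sqrt\alpha}\leq\rho\leq4\}$. Comparison with linear differential equations, using \eqref{drift}, gives
\begin{equation}\label{path}
\begin{aligned}
C^{-1}e^{-C\tau}\rho(x)\leq\rho(X_\tau)&\leq\rho(x)+\mu^{-1/4}&&(0\leq\tau\leq T_*),\\
\rho(X_\tau)&\leq\mu^{-2\alpha}&&(T\leq\tau\leq T_*).
\end{aligned}
\end{equation}
In particular $\rho(X_\tau)\geq\mu^{-o(1)}$. All integrands below are tame, so we may ignore the exceptional event. Put
$$U_j=\big\{(Ce^{2CT})^j\mu^{-\sqrt\alpha}\leq\rho\leq4-j\mu^{-1/4}\big\}.$$
Paths starting in $U_{j+1}$ stay in $U_j$ up to time $2T$. For each fixed $j$, the set $U_j$ contains $U=\{\mu^{-3\alpha}\leq\rho\leq3\}$.

\vspace{1mm}
\emph{Step 2: a function $F$ with $\Delta F\approx-\mu$.}
Let $\bar y(t)=y(t,p_0)$ for some fixed $p_0$. On $[\mu^{-1/10},\frac12]$, iterate the relation $s'=(\mu+s'')/\bar y$, starting from $s'=\mu/\bar y$. By \eqref{drift}, each iteration improves the error by a factor $O(\mu^{-4/5})$. A slowly growing number of iterations gives a function $s$ with
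$$s''-\bar ys'\approx-\mu,\qquad c/t\leq s'\leq C/t,\qquad|s^{(j)}|\leq C_jt^{-j}\quad(j\geq1).$$
Normalize it by $s(\frac12)=0$. By (B), $\Delta s(\rho)\approx-\mu$ where $\mu^{-1/10}\leq\rho\leq\mu^{-\alpha}$.

Let $g=\chi(\rho)s(\rho)$, where the cut-off $\chi$ is supported in this range and equals $1$ on $[2\mu^{-1/10},\mu^{-\alpha}/2]$. We can arrange that $g$, $\nabla g$ and $\Delta g$ are tame. Put
$$u_\tau=P_\tau g,\qquad F=u_{T_*}+T_*,\qquad W=|\nabla F|^2.$$
By \eqref{path}, $\partial_\tau u_\tau=\mu^{-1}P_\tau\Delta g\approx-1$ on $U_0$ for $T\leq\tau\leq T_*$. Where $\rho\leq\mu^{-\alpha}/3$ in $U_0$, this holds for all $\tau\leq T_*$. Therefore, on $U_0$,
\begin{equation}\label{F}
\begin{gathered}
\Delta F\approx-\mu,\qquad u_\tau\approx F-\tau\quad(T\leq\tau\leq T_*),\\
F\approx s(\rho)\quad\text{where }\rho\leq\mu^{-\alpha}/3.
\end{gathered}
\end{equation}

\emph{Step 3: extrapolation in time.}
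Let $V_a$ be the standard Killing fields, normalized so that $\Delta=\sum V_a^2$ and $|\nabla v|^2=\sum(V_av)^2$. They commute with $\Delta$. Fix $x$ and $\tau_0>0$. For $0\leq\tau\leq\tau_0$, the non-negative functions
$$\phi_j(\tau)=P_\tau\Big(\sum_{a_1,\ldots,a_j}(V_{a_1}\cdots V_{a_j}u_{\tau_0-\tau})^2\Big)(x)$$
satisfy $\phi_j'=2\phi_{j+1}/\mu$. So all their derivatives are non-negative, and Taylor's formula gives
\begin{equation}\label{abs}
0\leq\phi_j^{(D)}(\tau)\leq D!\,\phi_j(\tau_0)/(\tau_0-\tau)^D.
\end{equation}
Every geodesic is an orbit of a unit combination of the $V_a$. Hence the case $j=0$ shows that $u_{\tau_0}$ has tame derivatives of each order when $\tau_0\geq1$. By (I), the last two relations in \eqref{F} may be differentiated on $U_1$.

Now take $\tau_0=T_*$. Then $\phi_1(0)=W(x)$, and $\phi_1(T_*)=P_{T_*}|\nabla g|^2(x)$ is tame. Put $D=\lfloor\frac1{30}\log\mu\rfloor$ and $\tau_i=T(1+i/D)$ for $1\leq i\leq D$. By \eqref{abs}, Lagrange interpolation at these nodes gives
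$$\Big|\phi_1(0)-\sum_ic_i\phi_1(\tau_i)\Big|\leq\phi_1(T_*)\Big(\frac{2T}{T_*-2T}\Big)^D\approx0.$$
The weights satisfy
$$\sum_i|c_i|\leq\sum_i\frac{(2D)^{D-1}}{(i-1)!\,(D-i)!}\leq(4e)^D\leq\mu^{1/12}.$$

Define $b$ by $b(s(t))=s'(t)^2$ for $\mu^{-\sqrt\alpha}\leq t\leq\mu^{-\alpha}$. It extends to $\mathbb R$ so that $b$ and each of its derivatives is at most $\mu^{o(1)}$ in absolute value. For $x\in U_2$, relations \eqref{path} and \eqref{F} give $|\nabla u_{T_*-\tau_i}|^2\approx b(F)$ at $X_{\tau_i}$. Thus
\begin{equation}\label{extra}
W(x)\approx\sum_ic_i\,\mathbb E\,b\big(F(X_{\tau_i})\big)\qquad(x\in U_2).
\end{equation}

\emph{Step 4: $W$ is almost a function of $F$.}
We construct functions $a_j$ on $\mathbb R$, with $a_j$ and each of its derivatives $O(\mu^{1/10})$, such that
$$W=a_j(F)+O(\mu^{C_1-j/2})\quad\text{on }U_j,$$
where $C_1>0$ is independent of $j$. Since $W$ is tame, we can take $a_1=0$. Given $a_j$, put $G_0(v,\tau)=b(v-\tau)$ and define $G_{l+1}$ by
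$$(\partial_\tau+\partial_v)G_{l+1}=\mu^{-1}a_j\,\partial_v^2G_l,\qquad G_{l+1}(\cdot,0)=0.$$
For $\tau\leq2T$, each $v$-derivative of $G_l$ is $O(\mu^{o(1)-9l/10})$. A sufficiently long finite sum $G$ of the $G_l$ therefore satisfies
$$(\partial_\tau+\partial_v)G=\mu^{-1}a_j\,\partial_v^2G+O(\mu^{-j-1}).$$
Let $x\in U_{j+1}$. Since $\Delta F\approx-\mu$ along the path, It\^o's formula gives
$$\frac{d}{d\tau}\,\mathbb E\,G\big(F(X_\tau),\tau_i-\tau\big)=\mu^{-1}\mathbb E\big[(W-a_j(F))\,\partial_v^2G\big]+O(\mu^{-j-1}).$$
Integrating, we obtain
$$\mathbb E\,b\big(F(X_{\tau_i})\big)=G(F(x),\tau_i)+O(\mu^{C_1-j/2-1+o(1)}).$$
By \eqref{extra}, the function $a_{j+1}=\sum_ic_iG(\cdot,\tau_i)$ has the required properties.

Letting $j$ grow slowly with $k$, we obtain a function $a$ such that
\begin{equation}\label{trans}
W\approx a(F)\ \text{ on }U,\qquad|a^{(l)}|\leq\mu^{1/8}\ \text{ for each fixed }l\geq0.
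\end{equation}

\emph{Step 5: $F$ is almost a function of $\rho$.}
Put $t_0=\mu^{-2\alpha}$ and $v_0=s(t_0)$. Let $\Phi$ solve
$$\Phi''=\tfrac12a'(\Phi),\qquad\Phi(t_0)=v_0,\qquad\Phi'(t_0)=\sqrt{a(v_0)}\approx s'(t_0).$$
Then $\Phi'^2=a(\Phi)$ and $|\Phi''|\leq\mu^{1/8}$. All derivatives of $\Phi$ are tame, and the third and fourth are at most $\mu$ in absolute value.

Fix $K\geq1$. Let $t_1\leq1-\mu^{-K}$ be maximal such that $\Phi'\geq\mu^{-K-1}$ on $[t_0,t_1]$. With $\varepsilon=\mu^{-K-2}$, the restriction of $\Phi$ to $[t_0-\varepsilon,t_1+\varepsilon]$ has an inverse $\Psi$ with tame derivatives. We claim that
\begin{equation}\label{dist}
\Psi(F)\approx\rho\qquad\text{where }t_0\leq\rho\leq t_1+\varepsilon/2.
\end{equation}

First, $F\geq v_0$ on $\{t_0\leq\rho\leq3\}$ up to a negligible error. Indeed, the diffusion reaches $\{\rho=t_0\}$ at a time $\tau'\leq T$, and $F(x)\approx\mathbb E[F(X_{\tau'})+\tau']$.

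Next, \eqref{trans} gives $|\nabla\Psi(F)|\approx1$ on the part of $U$ where $\Psi(F)$ is defined. Integrating outward along normal geodesics gives $\Psi(F)\leq\rho$, up to a negligible error. Conversely, follow $-\nabla F$ from $x$ at unit speed. The function $\Psi(F)$ decreases at rate $\approx1$. By the first remark, the curve must reach $\{\rho=t_0\}$ within length $\Psi(F(x))-t_0$, up to a negligible error. It cannot reach $\{\rho=3\}$ within this length. The length is at least $\rho(x)-t_0$, and \eqref{dist} follows.

\vspace{1mm}
\emph{Step 6: the mean curvature of the parallel hypersurfaces.}
We first check that $\nabla y$ and $\Delta y$ are tame where $1-\rho$ is sizable. Let $\varphi$ have tame derivatives on $[-\Lambda_-,\Lambda_+]$. In the formulas for the gradient and Hessian of $\tr\varphi(A)$, we may replace $\varphi'(A)$ by $\varphi'(A)-\varphi'(0)$, because $\tr A=0$. This matrix has tame Hilbert--Schmidt norm. By Lemma \ref{der} and Simons' identity, $\tr\varphi(A)$ has tame gradient, tame Laplacian, and Hessian of tame Hilbert--Schmidt norm.

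The Laplacian of the level set $\{\rho=t\}$ is
$$\Delta_t=J^{-1}\operatorname{div}\big(J\beta(A)\nabla\,\cdot\,\big),$$
where $\beta(\lambda)=(\cos t-\lambda\sin t)^{-2}$ and $J=\det\beta(A)^{-1/2}$. The matrix $\beta(A)-\beta(0)$ has tame Hilbert--Schmidt norm, and $\nabla\log J$ is tame. By the Codazzi equation,
$$(\operatorname{div}\beta(A))_l=\sum_i\big(\beta[\lambda_i,\lambda_l]-\beta[0,\lambda_l]\big)h_{iil},$$
and this vector is tame too. Hence $\Delta y=\partial_t^2y-y\,\partial_ty+\Delta_ty$ is tame.

Put $Y=(\mu+\Phi'')/\Phi'$. By \eqref{F}, \eqref{trans} and \eqref{dist},
$$\Delta\big(\rho-\Psi(F)\big)\approx Y(\rho)-y.$$
Let $t_0+\varepsilon\leq\rho(x)\leq t_1$. Apply It\^o's formula to the negligible function $\rho-\Psi(F)$ over a time $\mu^{-L}$, with $L$ large. The diffusion leaves the region of \eqref{dist} only with negligible probability. So the time average of $\mathbb E(Y-y)(X_\tau)$ is negligible. This average differs from $(Y-y)(x)$ by $O(\mu^{C-L})$, since $\Delta(Y-y)$ is tame. As $L$ is arbitrary,
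\begin{equation}\label{yphi}
y(t,p)\approx\frac{\mu+\Phi''(t)}{\Phi'(t)}\qquad(t_0+\varepsilon\leq t\leq t_1,\ p\in M).
\end{equation}
By \eqref{drift}, this implies $\Phi'(t)\geq c(1-t)$. In particular $\Phi'(t_1)>\mu^{-K-1}$, and so $t_1=1-\mu^{-K}$. Recall that $K$ is arbitrary.

\vspace{1mm}
\emph{Step 7: the first focal points.}
Write the focal times $\theta_i/r_+$ as $1+\delta_i$, where $\delta_i\geq0$, and put $d=1-t\leq\frac12$. Since $\sum\sin^{-2}\theta_i=\sigma$, at most $C\mu$ of the $\delta_i$ are $\leq\frac12$. The other terms of \eqref{y} have total $t$-derivative $O(\mu)$. Therefore
\begin{equation}\label{poles}
y=\sum_{\delta_i\leq1/2}\frac1{\delta_i+d}+R(p)+O(\mu d),\qquad R(p)=O(\mu).
\end{equation}

At some point of $M$ we have $\delta_1=0$. There \eqref{yphi} and \eqref{poles} give $\Phi'(1-d)\leq C\mu d$ for $d=\mu^{-K}$, $K\geq2$. So $\Phi'(1)\approx0$. Consequently $\Phi'''(1)=\frac12a''\Phi'(1)\approx0$. The bound $\Phi'(1-d)\geq cd$ gives $\Phi''(1)\leq-c/2$. Expanding \eqref{yphi} at $t=1$, we find at every point of $M$
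$$y=\frac{\tilde m}{d}+O(\mu^2d)\quad(\mu^{-K}\leq d\leq\mu^{-2}),\qquad\tilde m=-\frac{\mu+\Phi''(1)}{\Phi''(1)}.$$
Comparison with \eqref{poles} yields
\begin{equation}\label{last}
\sum_{\delta_i\leq1/2}\frac d{\delta_i+d}=\tilde m-R(p)d+O(\mu^2d^2).
\end{equation}
Subtract this identity from the same one at $2d$:
$$\sum_{\delta_i\leq1/2}\frac{\delta_id}{(\delta_i+d)(\delta_i+2d)}=O(\mu d).$$
All terms are non-negative. If some $\delta_i$ lay in $[\mu^{-K},\mu^{-3}]$, the choice $d=\delta_i$ would give $\frac16\leq O(\mu^{-2})$. So each $\delta_i$ is either negligible or larger than $\mu^{-3}$.

Let $m$ be the number of negligible $\delta_i$ at $p$. Taking $d=\mu^{-K}$ in \eqref{last}, for arbitrary $K$, gives first $m\approx\tilde m$ and then
$$R(p)+\sum_{\mu^{-3}<\delta_i\leq1/2}\frac1{\delta_i}\approx0.$$
The first relation shows that $m$ does not depend on $p$, and $m\geq1$ because $\delta_1=0$ somewhere. Thus $\Omega_+$ is $\mu$-regular. The second relation is \eqref{cartan}. \qed

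\end{document}
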